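\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\cinf}{C^\infty}
\newcommand{\del}{\partial}
\newcommand{\nh}{\tfrac{n}{2}}
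\newcommand{\Hn}{\bbH^{n+1}}

\begin{document}
\title{Resonance rigidity of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hyperbolic space of any dimension is determined by its resonances, among all Riemannian manifolds that agree with it outside a compact set. Every nontrivial change of the metric or topology creates infinitely many new resonances. Their counting function is not $o(r)$ in odd dimensions and not $O(r)$ in even dimensions. A real potential may be included as well, with one restriction in dimension five. The main tool in odd dimensions is a concavity theorem for the forward scattering amplitude.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the hyperbolic space $\Hn$ cannot be modified on a compact set without creating new resonances. Borthwick-Wang \cite{BW} studied this question for potentials and settled it in a range of dimensions. We will allow the metric and topology to change too, and we treat all dimensions.

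Let $(X,g)$ be a smooth, connected, complete Riemannian manifold without boundary, of dimension $n+1\ge2$. We assume that there is an isometry
\[
X\setminus K \cong \Hn\setminus K_0,
\]
with $K\subset X$ compact and $K_0$ a closed ball. A \emph{perturbation} of the hyperbolic Laplacian is an operator
\[
P := \Delta_g+V,\qquad V\in\cinf_0(X,\bbR),
\]
where $\Delta_g\ge0$. We call $P$ \emph{trivial} if $(X,g)$ is isometric to $\Hn$ and $V=0$.

The resolvent $R_P(s):=(P-s(n-s))^{-1}$ continues meromorphically to $s\in\bbC$. Its poles, listed with multiplicity, form the resonance set $\calR_P$, and by \cite[\S2]{B10},
\begin{equation}\label{N.bound}
N_P(r):=\#\{\zeta\in\calR_P: |\zeta-\nh|\le r\}=O(r^{n+1}).
\end{equation}
The free resonance set $\calR_0$ is empty in odd dimensions. In even dimensions it consists of the points $0,-1,-2,\dots$, with multiplicities that saturate \eqref{N.bound}. We write $\calN_P$ for the set of \emph{new} resonances, meaning the points of $\calR_P$ that do not occur in $\calR_0$, listed without multiplicity.

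For a nonzero potential on $\Hn$, it is shown in \cite{BW} that $\calR_P\ne\calR_0$ if the dimension is even or equal to 3. The difference is infinite in even dimensions, subject to conditions on $\int V\,dg$ in dimensions 2 and 4. In odd dimensions a nonempty resonance set satisfies $\limsup N_P(r)/r>0$, but the existence of a resonance in dimensions $5,7,\dots$ was left open.

For metrics, Guillop\'e-Zworski \cite{GZ} and Borthwick \cite{B08} obtained lower bounds of order $r^{n+1}$. These do not separate a perturbation from $\Hn$. In even dimensions the count includes the free resonances, and in odd dimensions it includes conformal scattering poles that are present for $\Hn$ itself. Maximal growth is known for generic metrics \cite{BCHP} and generic potentials \cite{BC}, and Borthwick-Perry \cite{BP} proved compactness results for isoresonant metrics. In Euclidean space, S\'a Barreto-Tang \cite{SBT} and Tang \cite{Tang} showed that a metric has resonances if its second heat invariant is nonzero. The obstacle to extending that approach is that heat invariants of metrics have no definite sign in high dimensions.

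Our main result is the following:

\begin{theorem}\label{main.thm}
Let $P=\Delta_g+V$ be a nontrivial perturbation.
\begin{enumerate}[label=(\roman*), parsep=4pt, leftmargin=2\parindent]
\item If the dimension is even, then
\[
\lim_{r\to\infty}\ \frac1{\log r}\sum_{\substack{\zeta\in\calN_P\\ 1\le|\zeta-\frac n2|\le r}}\frac1{|\zeta-\nh|}=\infty .
\]
In particular, the counting function of $\calN_P$ is not $O(r)$.
\item If the dimension is odd, then $\calR_P$ is infinite and
\[
\limsup_{r\to\infty}\frac{N_P(r)}r>0 .
\]
In dimension five we assume here that either $V=0$ or $(X,g)=\bbH^5$.
\end{enumerate}
\end{theorem}

There is no smallness, curvature, nontrapping, or topological hypothesis. For the Laplacian itself there is no exceptional dimension:

\begin{corollary}
If all but finitely many resonances of $\Delta_g$ are resonances of $\Hn$, then $(X,g)$ is isometric to $\Hn$.
\end{corollary}

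The case $X=\Hn$ of Theorem~\ref{main.thm} answers the existence questions left open in \cite{BW}. We do not reach the order $r^{n+1}$ of the upper bound, and we leave open the simultaneous perturbation of metric and potential in dimension five.

Apart from dimension three, the proof does not depend on the sign of any local invariant. We use instead the fact that the relative scattering matrix is the identity at certain points $s=\nh+k$, which reflects the locality theorem of Graham-Zworski \cite{GrZ}. At these points the derivative of the scattering determinant is proportional to the average $F$ of the forward scattering amplitude. We will show that $F$ is a strictly concave function of the energy below the spectrum, unless $P$ is trivial (Theorem~\ref{concave.thm}). In odd dimensions, absence of resonances would force three points of its graph to be collinear. In even dimensions there are infinitely many special points, and we combine Pad\'e approximation with Carleman's formula.

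The concavity argument was suggested by the Donsker-Varadhan formula for principal eigenvalues \cite{DV} and by the sign of the Burnett coefficient in periodic homogenization \cite{COV}. For a Euclidean potential, concavity can be read off from the classical forward dispersion relation.

The paper is organized as follows. In \S\ref{amp.sec} we define the scattering amplitude and recall the results we need from \cite{B10}. The concavity theorem is proven in \S\ref{concave.sec}. In \S\ref{rank.sec} we show that a nontrivial perturbation has infinitely many nonzero phase shifts. These results are applied to resonances in \S\ref{exist.sec}.

\section{The scattering amplitude}\label{amp.sec}

We always write
\[
s=\nh+\nu,\qquad L:=P-\tfrac{n^2}4,
\]
so that $R_P(s)=(L+\nu^2)^{-1}$. Define $\nu_0\ge0$ by $\inf\operatorname{spec}L=-\nu_0^2$. After enlarging $K$, we may assume that $g$ is hyperbolic near $\del K$ and that $V$ is supported in the interior of $K$. We identify $X\setminus K$ with $\Hn\setminus K_0$.

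Let $(r,\theta)$ be polar coordinates about the center $o$ of $K_0$, and let $\rho:=1/\cosh r$. For $\omega\in\bbS^n$, the Busemann function
\[
\beta_\omega:=-\log(\cosh r-\sinh r\;\theta\cdot\omega)
\]
satisfies $|\nabla\beta_\omega|=1$ and $\dv\nabla\beta_\omega=-n$. Hence the plane waves
\[
e^\pm_\omega:=e^{(\frac n2\pm\nu)\beta_\omega}
\]
solve the free equation $(\Delta-s(n-s))e^\pm_\omega=0$. Off the diagonal, the free resolvent kernel has the expansion \cite[\S2]{BW}
\begin{equation}\label{R0.exp}
R_0(s;z,z')=\kappa(s)\sum_{k=0}^\infty \frac{a_k(s)}{(\cosh d(z,z'))^{s+2k}},\qquad
\kappa(s):=\frac{\pi^{-\frac n2}2^{-s-1}\Gamma(s)}{\Gamma(s-\frac n2+1)},
\end{equation}
with $a_0=1$. The function $\rho(z)\cosh d(z,z')$ is smooth in $(\rho^2,\theta)$ up to $\rho=0$, where it equals $e^{-\beta_\theta(z')}$. Thus $\rho^{-s}R_0(s;z,z')$ is also smooth up to $\rho=0$, with boundary value $\kappa(s)e^+_\theta(z')$.

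Choose $\chi\in\cinf_0(X)$ equal to 1 near $K$, and define the distorted plane waves
\begin{equation}\label{u.def}
u^\pm_\omega:=(1-\chi)e^\pm_\omega+R_P(s)[\Delta,\chi]e^\pm_\omega .
\end{equation}
They solve $(L+\nu^2)u^\pm_\omega=0$. On $X\setminus K$ we set $v^\pm_\omega:=u^\pm_\omega-e^\pm_\omega$. For $\re\nu>\nu_0$, the solution $u_\omega^\pm$ is characterized by $v^\pm_\omega\in L^2$, so it does not depend on $\chi$. Moreover,
\begin{equation}\label{v.R0}
(1-\chi)v^\pm_\omega=-R_0(s)[\Delta,\chi]v^\pm_\omega
\end{equation}
on $\Hn$, first for $\re\nu>\nu_0$ and then by continuation. It follows that $\rho^{-s}v^\pm_\omega$ is smooth in $(\rho^2,\theta)$ up to $\rho=0$, and that
\begin{equation}\label{T.def}
\rho^{-s}v^-_\omega\big|_{\rho=0}=-\kappa(s)\,T(\nu;\theta,\omega),\qquad
T(\nu;\theta,\omega):=\int e^+_\theta\,[\Delta,\chi]v^-_\omega\,dg .
\end{equation}
For $\nu>0$, separation of variables shows that a solution of the free equation on $\Hn\setminus K_0$ that is $o(\rho^s)$ vanishes identically. We refer to this as \emph{uniqueness at infinity}.

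The \emph{scattering amplitude} $T(\nu)$ is the operator on $L^2(\bbS^n)$ with the smooth kernel \eqref{T.def}. It is holomorphic wherever $R_P(s)$ is, and real for real $\nu$. The forward amplitude and its integral are
\[
f(\nu,\omega):=T(\nu;\omega,\omega),\qquad F(\nu):=\int_{\bbS^n}f(\nu,\omega)\,d\omega=\tr T(\nu).
\]
For $\re\nu\ge\nu_0+1$, the spectral theorem gives $\|R_P(s)\|\le1$, and so $R_P(s):L^2\to H^1$ has norm $O(|\nu|)$. Differentiating \eqref{T.def} in $\theta$ then gives the trace norm bound
\begin{equation}\label{T.bound}
\|T(\nu)\|_1\le C|\nu|^Ce^{C\re\nu},\qquad \re\nu\ge\nu_0+1 .
\end{equation}

The scattering matrix $S_P(s)$ maps $\varphi$ to $\varphi'$ when a solution of $(L+\nu^2)u=0$ has leading terms $\rho^{n-s}\varphi+\rho^s\varphi'$. It is unitary for $\re s=\nh$, and $S_P(s)^{-1}=S_P(n-s)$. We regard the relative scattering determinant as a function of $\nu$,
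\[
\tau(\nu):=\det\bigl[S_P(s)S_0(s)^{-1}\bigr],\qquad \tau(\nu)\tau(-\nu)=1 .
\]

\begin{lemma}\label{S.lemma}
We have $S_P(s)S_0(s)^{-1}=I+c(\nu)T(\nu)$, where
\[
c(\nu):=(2\pi)^{-n-1}\sin(\pi\nu)\,\Gamma(\nh+\nu)\Gamma(\nh-\nu).
\]
In particular, if $c(k)=0$ and $R_P$ is regular at $\nh+k$, then
\begin{equation}\label{sum.rule}
\tau(k)=1,\qquad \tau'(k)=c'(k)F(k).
\end{equation}
\end{lemma}

\begin{proof}
Let $\re s=\nh$, $s\ne\nh$, and $\varphi\in\cinf(\bbS^n)$. The free Poisson operator at $n-s$ has kernel $\kappa(n-s)e^-_\omega$, so by \cite[\S4]{BW},
\[
(n-2s)\kappa(n-s)\int e^-_\omega\,\varphi(\omega)\,d\omega\sim\rho^s\varphi+\rho^{n-s}S_0(n-s)\varphi .
\]
By \eqref{T.def}, replacing $e^-_\omega$ with $u^-_\omega$ adds the term $2\nu\kappa(s)\kappa(n-s)\rho^sT\varphi$. The reflection formula gives $2\nu\kappa(s)\kappa(n-s)=c(\nu)$. This proves the identity on the critical line, and hence everywhere.
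\end{proof}

The factor $c$ depends on the parity of the dimension:
\begin{equation}\label{c.parity}
c(\nu)=\begin{dcases}
C_n\,\nu\prod_{j=1}^{n/2-1}(j^2-\nu^2),& n+1\text{ odd},\\
c_0(\nu)\tan(\pi\nu),& n+1\text{ even},
\end{dcases}
\end{equation}
where $C_n>0$ and $c_0$ is a nonzero polynomial.

The link between $\tau$ and the resonances is provided by the following results of Borthwick \cite[Prop.~3.1, Thm.~3.4, Cor.~3.6]{B10}.

\begin{proposition}\label{B.prop}
Let $H_P$ and $H_0$ be the Hadamard products of genus $n+1$ over $\calR_P$ and $\calR_0$.
\begin{enumerate}[(a)]
\item There is a polynomial $q$ of degree at most $n+1$ such that
\[
\tau(\nu)=e^{q(\nu)}\,\frac{H_P(n-s)}{H_P(s)}\,\frac{H_0(s)}{H_0(n-s)} .
\]
\item Let $\Theta(t)$ be the regularized trace of $\cos(t\sqrt L)$, minus the same quantity for $\Hn$. As distributions on $t>0$,
\[
2\Theta(t)=\sum_{\zeta\in\calR_P}e^{(\zeta-\frac n2)t}-\sum_{\zeta\in\calR_0}e^{(\zeta-\frac n2)t}.
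\]
\item If $\vol K=\vol K_0$, then the continuous argument of $\tau(i\xi)$ is $O(\xi^n)$ as $\xi\to+\infty$.
\end{enumerate}
\end{proposition}

\section{Concavity of the forward amplitude}\label{concave.sec}

In this section $\nu$ is real and $\nu>\nu_0$. Since the energy is $n^2/4-\nu^2$, concavity in the energy is the same as concavity in $\nu^2$.

\begin{theorem}\label{concave.thm}
For each $\omega$, $f(\nu,\omega)$ is a concave function of $\nu^2\in(\nu_0^2,\infty)$. If $P$ is nontrivial, then $F(\nu)$ is a strictly concave function of $\nu^2$. If $(X,g)=\Hn$, then $F$ is nondecreasing.
\end{theorem}

We will prove this by finding an exact formula for the distance from the graph of $f$ to its tangent lines.

Fix $\omega$ and drop it from the notation, using a subscript for the spectral parameter instead. Take half-space coordinates $(x,y)\in\bbR^n\times\bbR_+$ with $\omega=\infty$ and $o=(0,1)$. Then
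\[
\beta_\omega=t:=\log y,\qquad dg=y^{-n}\,dx\,dt,\qquad \rho=\frac{2y}{\Lambda},\qquad \Lambda:=1+|x|^2+y^2 .
\]
On $X\setminus K$ we write
\[
u^\pm_\nu=(1+\psi^\pm_\nu)\,y^{\frac n2\pm\nu}.
\]
Gradients are measured in the metric $g$.

\begin{lemma}\label{psi.lemma}
The functions $u_\nu^\pm$ are positive on $X$. On $X\setminus K$, the functions $1+\psi_\nu^\pm$ are bounded below by a positive constant, and
\begin{equation}\label{psi.est}
|\psi_\nu^+|\le C\Lambda^{-s},\qquad |\nabla\psi_\nu^+|\le Cy\Lambda^{-s-\frac12},\qquad |\psi_\nu^-|+|\nabla\psi_\nu^-|\le Cy^{2\nu}\Lambda^{-s}.
\end{equation}
For $y$ sufficiently large,
\begin{equation}\label{psi.int}
\int_{\bbR^n}\psi_\nu^-(x,y)\,dx=-\frac{f(\nu)}{2\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Write $v^\pm=\rho^sW^\pm$. Since $W^\pm$ is smooth in $(\rho^2,\theta)$, it is bounded and $|\nabla W^\pm|=O(\rho)$. We have
\[
\psi^+=(2/\Lambda)^sW^+,\qquad \psi^-=y^{2\nu}(2/\Lambda)^sW^- .
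\]
Both $\rho$ and $|\nabla\log\Lambda|$ are at most $2y\Lambda^{-1/2}$, and \eqref{psi.est} follows.

At a point of $X\setminus K$ where $u^\pm<0$, we have $e^\pm<|v^\pm|$, so that $|u^\pm|+|\nabla u^\pm|=O(\rho^s)$. Hence $\min(u^\pm,0)\in H^1(X)$. Pairing the equation for $u^\pm$ with this function shows that it vanishes, because $L+\nu^2\ge\nu^2-\nu_0^2>0$. The strong maximum principle then gives $u^\pm>0$.

The same argument applies on $X\setminus K$ to $u^+-\varepsilon R_0(s;\cdot,o)$, where $\varepsilon>0$ is chosen to make this function positive on $\del K$. It yields $u^+\ge c\rho^s$, so that $1+\psi^+\ge c\Lambda^{-s}$. Since $\psi^+\to0$ as $\Lambda\to\infty$, and $\psi^-\to0$ as $\rho\to0$, the lower bounds follow.

Finally, let $\varphi:=[\Delta,\chi]v^-$ and $m(t):=y^{-n/2}\int(1-\chi)v^-\,dx$. By \eqref{psi.est} the function $m$ is bounded, and by \eqref{v.R0},
\[
(-\del_t^2+\nu^2)m=-y^{-\frac n2}\int\varphi\,dx .
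\]
Convolving with $e^{-\nu|t|}/2\nu$ gives, for large $t$,
\[
m(t)=-\frac{e^{-\nu t}}{2\nu}\int y^s\varphi\,dg=-\frac{e^{-\nu t}}{2\nu}f(\nu),
\]
which is \eqref{psi.int}.
\end{proof}

Now fix $\mu>\nu_0$. By positivity, we can define smooth functions $a>0$ and $b$ on $X$ by
\[
u^\pm_\mu=a\,e^{\pm\mu b}.
\]
The sum and difference of the equations for $u^\pm_\mu$ give
\begin{equation}\label{ab.eq}
\dv(a^2\nabla b)=0,\qquad La+\mu^2(1-|\nabla b|^2)a=0 .
\end{equation}
The boundary value $h(x):=1+\psi^+_\mu(x,0)$ is bounded above and below, and $h-1\in L^1(\bbR^n)$. It therefore has a finite relative entropy,
\[
E:=\int_{\bbR^n}(h\log h-h+1)\,dx\ \ge0,
\]
which vanishes only if $h\equiv1$.

\begin{proposition}\label{tangent.prop}
There is a constant $B$, depending on $\mu$ and $\omega$, such that for all $\nu>\nu_0$,
\begin{equation}\label{tangent}
f(\nu)=f(\mu)+B(\nu^2-\mu^2)-\frac{(\nu-\mu)^2}{2\mu}E-\int_Xa^2|\nabla\eta|^2\,dg,
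\end{equation}
where $\eta$ is defined by $u^-_\nu=ae^{-\nu b+\eta}$. If $(X,g)=\Hn$, then $B\ge0$.
\end{proposition}

\begin{proof}
By \eqref{ab.eq},
\[
(L+\nu^2)(ae^{-\nu b})=(\nu^2-\mu^2)(1-|\nabla b|^2)\,ae^{-\nu b}.
\]
The equation for $u^-_\nu$ therefore becomes
\begin{equation}\label{eta.eq}
\dv\bigl(a^2\nabla\eta-2\nu\eta\,a^2\nabla b\bigr)+a^2|\nabla\eta|^2=(\nu^2-\mu^2)\,a^2(1-|\nabla b|^2).
\end{equation}
On $X\setminus K$ we have $a^2=y^n\alpha$ and $b=t+\gamma$, where
\[
\alpha=(1+\psi^+_\mu)(1+\psi^-_\mu),\qquad \gamma=\frac1{2\mu}\log\frac{1+\psi^+_\mu}{1+\psi^-_\mu},
\]
and also
\begin{equation}\label{eta.ext}
\eta=\log(1+\psi^-_\nu)+\frac{\nu-\mu}{2\mu}\log(1+\psi^+_\mu)-\frac{\nu+\mu}{2\mu}\log(1+\psi^-_\mu).
\end{equation}
Lemma~\ref{psi.lemma} shows that $a^2|\nabla\eta|^2$ is integrable over $X$.

We apply the divergence theorem on the region $X_R:=K\cup\{|t|\le R\}$, for $R$ large. On $X_R$, the functions $\alpha-1$, $\gamma$, $\eta$ and their gradients are $O(|x|^{-n-\varepsilon})$, so there is no flux through $|x|=\infty$. The limits of the fluxes through $t=\pm R$ are computed from two consequences of Lemma~\ref{psi.lemma}.
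\begin{itemize}
\item As $t\to+\infty$, the functions $\psi^\pm$ and $\nabla\psi^\pm$ tend to zero uniformly and remain bounded in $L^1(dx)$. Thus only linear terms contribute. Of these, $\psi^+$ and $\nabla\psi^+$ tend to zero in $L^1(dx)$, while \eqref{psi.int} gives the integral of $\psi^-$ and shows that $\int\del_t\psi^-dx=0$.
\item As $t\to-\infty$, we have $\psi^+_\mu\to h-1$ in $L^1(dx)$, while $\psi^-$ and $\nabla\psi^\pm$ tend to zero both uniformly and in $L^1(dx)$.
\end{itemize}

Consider first the divergence-free field $a^2\nabla b$. The integral $\int(\alpha\,\del_tb-1)\,dx$ has the same value at $t=R$ and $t=-R$. Letting $R\to\infty$ gives $\int(h-1)\,dx=-f(\mu)/2\mu$, so that
\begin{equation}\label{hlogh}
\int h\log h\,dx=E-\frac{f(\mu)}{2\mu}.
\end{equation}
The upward flux of the vector field in \eqref{eta.eq} is $\int\alpha(\del_t\eta-2\nu\eta\,\del_tb)\,dx$. By \eqref{eta.ext}, its limits as $t\to+\infty$ and $t\to-\infty$ are, respectively,
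\[
f(\nu)-\frac{\nu(\nu+\mu)}{2\mu^2}f(\mu)\qquad\text{and}\qquad-\frac{\nu(\nu-\mu)}{\mu}\int h\log h\,dx .
\]
Subtracting these and using \eqref{hlogh}, we obtain from \eqref{eta.eq} that
\[
f(\nu)-\frac{\nu^2}{\mu^2}f(\mu)+\frac{\nu(\nu-\mu)}{\mu}E+\int_Xa^2|\nabla\eta|^2dg=(\nu^2-\mu^2)M,
\]
where
\[
M:=\lim_{R\to\infty}\int_{X_R}a^2(1-|\nabla b|^2)\,dg .
\]
The calculation for any one value $\nu\ne\mu$ shows that this limit exists, and it does not involve $\nu$. Since $2\nu(\nu-\mu)=(\nu^2-\mu^2)+(\nu-\mu)^2$, we have proven \eqref{tangent} with
\[
B=\frac{f(\mu)}{\mu^2}+M-\frac E{2\mu}.
\]

If $X=\Hn$, then $\gamma=b-t$ is defined globally, and
\[
a^2(1-|\nabla b|^2)=a^2|\nabla\gamma|^2-2\dv(\gamma a^2\nabla b).
\]
The upward flux of $\gamma a^2\nabla b$ tends to $f(\mu)/4\mu^2$ as $t\to+\infty$, and to $(2\mu)^{-1}\int h\log h\,dx$ as $t\to-\infty$. With \eqref{hlogh}, this gives
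\[
B=\int a^2|\nabla\gamma|^2dg+\frac E{2\mu}\ge0. \qedhere
\]
\end{proof}

The case of equality in \eqref{tangent} will produce waves that cross $K$ without distortion. If such waves exist in every direction, then we can use them to construct the hyperboloid model.

\begin{lemma}\label{rigid.lemma}
Suppose that for every $\omega\in\bbS^n$ there are smooth functions $a_\omega>0$ and $b_\omega$ on $X$ such that
\[
|\nabla b_\omega|=1,\qquad \dv(a_\omega^2\nabla b_\omega)=0,\qquad La_\omega=0,
\]
with $b_\omega=\beta_\omega$ and $a_\omega=e^{n\beta_\omega/2}$ outside $K$. Then $P$ is trivial.
\end{lemma}

\begin{proof}
The hypotheses imply that $(L+\nu^2)(a_\omega e^{-\nu b_\omega})=0$ for every $\nu$. By unique continuation, a solution of this equation is determined by its restriction to $X\setminus K$. Taking $\nu=\nh$, we see that
\[
\phi:=a_\omega e^{-nb_\omega/2}
\]
is independent of $\omega$, equals 1 outside $K$, and satisfies $P\phi=0$.

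For $\nu=\nh+1$ the solution is $\phi e^{-b_\omega}$. Outside $K$ it equals $z\cdot\xi_\omega$, where
\[
z:=(\cosh r,\theta\sinh r),\qquad \xi_\omega:=(1,-\omega),
\]
and the dot is the Euclidean product on $\bbR^{n+2}$. Every linear relation among the $\xi_\omega$ thus holds among the functions $e^{-b_\omega}$, on all of $X$. Hence there is a smooth map $Z:X\to\bbR^{n+2}$, equal to $z$ outside $K$, such that
\[
e^{-b_\omega}=Z\cdot\xi_\omega\qquad\text{for all }\omega .
\]
Let $J:=\operatorname{diag}(-1,1,\dots,1)$. Since $Z\cdot\xi_\omega>0$ for all $\omega$, the vector $Z$ is future timelike, and $\sigma:=-Z^tJZ$ is positive.

Consider the Gram matrix $Q_{ij}:=\langle\nabla Z_i,\nabla Z_j\rangle_g$. The equations $|\nabla b_\omega|=1$ say that the quadratic form $Q-ZZ^t$ vanishes on the light cone. Therefore
\[
Q=ZZ^t+\lambda J
\]
for some smooth function $\lambda$. Because $\dim X=n+1$, the matrix $Q$ is singular, and so
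\[
0=\det Q=-\lambda^{n+1}(\lambda-\sigma).
\]
Outside $K$ we have $\lambda=\sigma=1$. Since $\sigma>0$ and $X$ is connected, it follows that $\lambda=\sigma$ everywhere. But then
\[
|\nabla\sigma|^2=4(JZ)^tQ(JZ)=4(\sigma^2-\lambda\sigma)=0,
\]
so $\lambda=\sigma\equiv1$.

Thus $Z$ maps $X$ into the hyperboloid $\Hn$, and $Q=ZZ^t+J$. This is also the Gram matrix of the coordinate functions for the hyperbolic metric, so $Z$ is a local isometry. Since $X$ is complete and $\Hn$ is simply connected, $Z$ is an isometry. Identifying $X$ with $\Hn$, we have $b_\omega=\beta_\omega$, and the divergence equation reduces to $\langle\nabla\phi,\nabla\beta_\omega\rangle=0$ for all $\omega$. Hence $\phi\equiv1$ and $V=P\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{concave.thm}]
By \eqref{tangent}, the graph of $f(\cdot,\omega)$, as a function of $\nu^2$, lies below a line of slope $B$ through any one of its points. This proves concavity, and also monotonicity when $X=\Hn$.

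Suppose that $F$ is affine in $\nu^2$ on an open interval. Since the functions $f(\cdot,\omega)$ are concave and depend continuously on $\omega$, each of them is affine on this interval. Fix $\omega$ and take $\mu<\nu$ in the interval. The last two terms of \eqref{tangent} must then vanish. Thus $h\equiv1$ and $\eta$ is constant, and letting $y\to\infty$ in \eqref{eta.ext} shows that $\eta=0$. By \eqref{eta.eq} and \eqref{ab.eq}, we have $|\nabla b|=1$ and $La=0$.

The condition $h\equiv1$ means that $v^+_\mu=o(\rho^{n/2+\mu})$, so $\psi^+_\mu=0$ by uniqueness at infinity. Now \eqref{eta.ext} reduces to
\[
\frac{\nu+\mu}{2\mu}\log(1+\psi^-_\mu)=\log(1+\psi^-_\nu).
\]
The right side is $O(y^{2\nu})=o(y^{2\mu})$ as $y\to0$. Hence the boundary value of $\rho^{-n/2-\mu}v^-_\mu$ vanishes, and $\psi^-_\mu=0$ as well. This shows that $a=e^{n\beta_\omega/2}$ and $b=\beta_\omega$ outside $K$. Since $\omega$ was arbitrary, $P$ is trivial by Lemma~\ref{rigid.lemma}.
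\end{proof}

\section{Rank of the scattering amplitude}\label{rank.sec}

For the even-dimensional case, we need to know that a nontrivial perturbation affects infinitely many channels.

\begin{proposition}\label{rank.prop}
If $P$ is nontrivial, then $T(\nu)$ has infinitely many nonzero eigenvalues, for all $\nu$ outside a countable set.
\end{proposition}

The proof uses the behavior of the kernel
\[
G_\nu(z,z'):=R_P(s;z,z')-R_0(s;z,z'),\qquad z,z'\in X\setminus K,
\]
as $\nu\to+\infty$. We write $d_g$ and $d_0$ for the distance functions of $X$ and $\Hn$.

\begin{lemma}\label{dist.lemma}
If $P$ is nontrivial, then there is a nonempty open subset of $(X\setminus K)^2$, disjoint from the diagonal and from the cut locus of $g$, on which
\begin{equation}\label{G.limit}
\lim_{\nu\to+\infty}\nu^{-1}\log|G_\nu(z,z')|=-d(z,z'),
\end{equation}
with either $d=d_g$ or $d=d_0$.
\end{lemma}

\begin{proof}
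By Varadhan's formula \cite{Var,Mol}, $t\log e^{-tL}(z,z')\to-d_g(z,z')^2/4$ as $t\to0$. The bounded potential does not affect this limit. Applying Laplace's method to $R_P(s)=\int_0^\infty e^{-\nu^2t}e^{-tL}dt$ gives, for $z\ne z'$,
\[
\nu^{-1}\log R_P(s;z,z')\to-d_g(z,z'),
\]
and similarly for $R_0$. Thus \eqref{G.limit} holds with $d=\min(d_g,d_0)$ wherever $d_g\ne d_0$. The cut locus is closed and has empty interior, so the lemma is proven unless $d_g=d_0$ on $(X\setminus K)^2$.

In that case, $K$ and $K_0$ have the same boundary distance function. (Radial projection onto $\del K$ shortens paths in $X\setminus K$, so $d_g$ is the intrinsic distance on $K$.) Hyperbolic balls are boundary rigid \cite{BCG}, \cite[Thm.~1.3]{BI}, \cite{PU}. That is, a compact manifold with the same boundary distance function as $K_0$ is isometric to $K_0$, by an isometry that fixes the boundary. Hence $X=\Hn$, and so $V\ne0$.

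The geodesic X-ray transform is injective on $\cinf_0(\Hn)$ \cite[Ch.~III]{Hel}. There is thus an open set of pairs $z,z'\notin K$ for which the mean value $\bar V$ of $V$ on the segment $[z,z']$ is nonzero. The off-diagonal heat kernel expansion gives
\[
e^{-tP}(z,z')-e^{-t\Delta}(z,z')=\bigl(-t\bar V+o(t)\bigr)\,e^{-t\Delta}(z,z')
\]
as $t\to0$, and Laplace's method yields \eqref{G.limit} with $d=d_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rank.prop}]
The determinant $\det(I+wT(\nu))$ has genus zero in $w$, and its Taylor coefficients are meromorphic in $\nu$. It therefore suffices to show that infinitely many of these coefficients are not identically zero. Suppose instead that the determinant always has degree less than $m$. For $\nu\in i\bbR\setminus\{0\}$, the operator $T(\nu)$ is normal by Lemma~\ref{S.lemma}, and so has rank less than $m$. By continuation of the $m\times m$ minors of the kernel, $\rank T(\nu)<m$ for all $\nu>\nu_0$.

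We claim that the kernel $G_\nu$ then has rank less than $m$, for $\nu>\nu_0$ with $\nu-\nh\notin\bbZ$. Fix $z'\in X\setminus K$, and take $\chi$ supported within a ball centered at $o$ whose closure excludes $z'$. The linear map
\[
v\mapsto\bigl(-\chi v+R_P(s)[\Delta,\chi]v\bigr)\big|_{X\setminus K}
\]
takes $R_0(s;\cdot,z')$ to $G_\nu(\cdot,z')$, and $e^-_\omega$ to $v^-_\omega$. If $Y\neq 0$ is a spherical harmonic of degree $l$, then the leading term of $\int e^-_\omega Y(\omega)\,d\omega$ at $r=0$ is a nonzero multiple of $\binom{\nu-n/2}{l}r^lY(\theta)$, and the binomial coefficient is nonzero. Expanding $R_0(s;\cdot,z')$ in spherical harmonics on the ball thus shows that $G_\nu(\cdot,z')$ lies in the closed span of the $v^-_\omega$. By \eqref{T.def} and uniqueness at infinity, this span has dimension $\rank T(\nu)$. This proves the claim.

Now let $d$ be as in Lemma~\ref{dist.lemma}. Off the diagonal and the cut locus, the mixed Hessian of a Riemannian distance function has rank $n\ge1$. We can thus find short curves $z(x)$ and $z'(x')$, with $(z(x),z'(x'))$ in the open set of the lemma, such that
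\[
\del_x\del_{x'}\,d(z(x),z'(x'))<0 .
\]
Choose $x_1<\dots<x_m$ and $x'_1<\dots<x'_m$. Removing an inversion from a permutation $\pi$ strictly decreases $\sum_i d(z(x_i),z'(x'_{\pi(i)}))$, so the identity is the unique minimizer. By \eqref{G.limit}, the diagonal term dominates the expansion of
\[
\det\bigl[G_\nu(z(x_i),z'(x'_j))\bigr]_{i,j=1}^m
\]
as $\nu\to\infty$. This determinant is therefore nonzero for large $\nu$, which contradicts the claim.
\end{proof}

\section{Existence of resonances}\label{exist.sec}

According to \eqref{c.parity}, the identities \eqref{sum.rule} are available at all large integers in even dimensions, but only at finitely many points in odd dimensions. The two cases require different arguments.

\subsection{Even dimensions}

Let $n+1$ be even. We separate the periodic factor in \eqref{c.parity} by defining
\[
D(\nu,w):=\det\bigl(I+w\,c_0(\nu)T(\nu)\bigr),
\]
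which is holomorphic for $\re\nu>\nu_0$ and $w\in\bbC$. Then $D(\nu,0)=1$, and
\[
\tau(\nu)=D(\nu,\tan\pi\nu),\qquad \tau'(\nu)=(\delta D)(\nu,\tan\pi\nu),
\]
where $\delta:=\del_\nu+\pi(1+w^2)\del_w$.

Let $\calA$ be the ring of holomorphic functions on $\re\nu>\nu_0+1$ that satisfy a bound $C|\nu|^Ce^{C\re\nu}$ on each smaller half-plane. This is an integral domain, closed under differentiation. By \eqref{T.bound}, the Taylor coefficients in $w$ of $D$ and $\delta D$ belong to $\calA$.

Fix an integer $\nu_*>\nu_0+2$. For a function $\Phi\not\equiv0$ that is meromorphic on $\re\nu\ge\nu_*$, Carleman's formula \cite[Ch.~1]{GO} gives
\begin{equation}\label{carleman}
\begin{split}
\sum_{\substack{1<|z|<R\\ \re z>0}}\Bigl(\frac1{|z|^2}-\frac1{R^2}\Bigr)\re z\;\ord_{\nu_*+z}\Phi
&\le\frac1{\pi R}\int_{-\pi/2}^{\pi/2}\log^+|\Phi(\nu_*+Re^{i\theta})|\,d\theta\\
&\quad+\frac1{2\pi}\int_{|y|\ge1}\log^+|\Phi(\nu_*+iy)|\,\frac{dy}{y^2}+O(1),
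\end{split}
\end{equation}
where poles have negative order. Simple zeros at the integers, or at the half-integers, contribute $\log R+O(1)$ to the left side. For $\Phi\in\calA$ the right side is bounded. We thus recover Carlson's theorem in the form we need: a nonzero element of $\calA$ cannot vanish at all large integers.

The idea is to apply \eqref{carleman} to the remainder in a Pad\'e approximation of $\delta D/D$. This remainder has more zeros at the integers than poles at the half-integers, and the excess must be balanced by new resonances.

\begin{proof}[Proof of Theorem~\ref{main.thm}(i)]
Fix $m\in\bbN$. We can find polynomials $U_1,U_2\in\calA[w]$, of degree at most $m$ and not both zero, such that
\[
\mathcal E:=U_1\,\delta D-U_2\,D=O(w^{2m+1}).
\]
Indeed, this is a system of $2m+1$ homogeneous linear equations in $2m+2$ unknowns over an integral domain. Since $D(\nu,0)=1$, we must have $U_1\ne0$. Define
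\[
\Phi(\nu):=\frac{\mathcal E(\nu,\tan\pi\nu)}{\tau(\nu)}=U_1(\nu,\tan\pi\nu)\frac{\tau'}{\tau}(\nu)-U_2(\nu,\tan\pi\nu).
\]

We first show that $\Phi\not\equiv0$. If $\Phi$ vanished identically, then the first nonzero Taylor coefficient of $\mathcal E$ in $w$ would vanish at all large integers, which Carlson's theorem forbids. Hence we would have $\mathcal E\equiv0$. By Proposition~\ref{rank.prop}, we can choose $\nu_1$ such that $D(\nu_1,\cdot)$ has infinitely many zeros and $U_1(\nu_1,\cdot)\ne0$. Take a zero $w_1\ne\pm i$ with $U_1(\nu_1,w_1)\ne0$, and write $w_1=\tan\pi(\nu_1+\vartheta)$ with $\vartheta\in\bbC$. The meromorphic function
\[
Y(\nu):=D(\nu,\tan\pi(\nu+\vartheta))
\]
vanishes at $\nu_1$. Because $\mathcal E\equiv0$, it satisfies a regular linear equation $Y'=(U_2/U_1)Y$ near this point, and so $Y\equiv0$. This is impossible, since $Y=1$ whenever $\nu+\vartheta$ is a large integer.

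Next we check that the right side of \eqref{carleman} is bounded, for integer values of $R$. On the contours involved, $\tan\pi\nu$ is bounded, so that
\[
\log^+|\Phi|\le C\re\nu+C\log|\nu|+\log^+|\tau'/\tau| .
\]
By Proposition~\ref{B.prop}(a) and \eqref{N.bound},
\[
\Bigl|\frac{\tau'}\tau(\nu)\Bigr|\le C|\nu|^C\Bigl(1+\sum_{|\nu_j|\le2|\nu|}|\nu-\nu_j|^{-1}\Bigr),
\]
where the $\nu_j$ are the zeros of the four Hadamard products. The mean value of $|\tau'/\tau|^{1/2}$ over the semicircle of radius $R$, or over the segments $R\le|y|\le2R$, is therefore $O(R^C)$. By Jensen's inequality, the corresponding means of $\log^+|\tau'/\tau|$ are $O(\log R)$. This gives the required bound.

It remains to count zeros and poles in $\re\nu>\nu_*$. At each integer we have $\tau=1$, so $\Phi$ vanishes to order at least $2m+1$. At each half-integer, $\Phi$ has a pole of order at most $m+1$, because a logarithmic derivative has only simple poles. The remaining poles of $\Phi$ are simple, and occur at zeros of $\tau$ that are not half-integers. For such a zero $\nu$, Proposition~\ref{B.prop}(a) shows that $\nh-\nu\in\calN_P$. Thus \eqref{carleman} gives
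\[
(2m+1)\log R\le(m+1)\log R+\sum\frac1{|\nu-\nu_*|}+O(1),
\]
where the sum is over the points with $\nh-\nu\in\calN_P$, $\re\nu>\nu_*$, and $1<|\nu-\nu_*|<R$. These points satisfy $|\nu|\le(1+\nu_*)|\nu-\nu_*|$. The lower limit of the quantity in Theorem~\ref{main.thm}(i) is therefore at least $m/(1+\nu_*)$, and $m$ was arbitrary.
\end{proof}

\subsection{Odd dimensions}

Let $n+1$ be odd, so that $\calR_0=\emptyset$. For small $t$, finite propagation speed reduces $\Theta(t)$ to an integral of wave kernels over a compact part of the diagonal. The Hadamard parametrix, which is a local construction valid for any metric \cite{Be}, \cite[\S6]{BW}, gives an expansion in the distributions
\[
I_k\,\frac{|t|^{2k-n-1}}{\Gamma(k-\frac n2)},\qquad k=0,1,2,\dots,
\]
with a remainder that is continuous and vanishes to arbitrarily high order at $t=0$. Here $I_k$ is a nonzero universal multiple of the $k$-th heat invariant of $L$, taken relative to $\Hn$. The terms with $k\le n/2$ are supported at $t=0$. Hence on some interval $(0,t_0)$ the wave trace is a continuous function, with
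\begin{equation}\label{theta.small}
\Theta(t)=I_{\frac n2+1}\,t+O(t^2).
\end{equation}

Our first step is a dichotomy that is known for potentials, by Christiansen \cite{Ch} and S\'a Barreto \cite{SB} in the Euclidean case and by \cite{BW} on $\Hn$. We give a proof that does not require a pointwise expansion of the scattering phase, since this is not available for general metrics.

\begin{proposition}\label{dichotomy.prop}
In odd dimensions, if $N_P(r)=o(r)$ then $\calR_P=\emptyset$.
\end{proposition}

\begin{proof}
List the resonances as $\zeta_j$, and set $z_j:=\zeta_j-\nh-\nu_0-1$. Then $\re z_j\le-1$ and $\sum|z_j|^{-2}<\infty$. By Proposition~\ref{B.prop}(b) and \eqref{theta.small}, the distribution $\sum e^{z_jt}$ is given on $(0,t_0)$ by a function that is $O(t)$. For $\varphi\in\cinf_0(0,\infty)$, integration by parts gives
\[
\Bigl|\int\varphi(t)e^{z_jt}\,dt\Bigr|\le|z_j|^{-2}\|\varphi''\|_{L^1}.
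\]
By approximation, we can therefore pair the sum with $t^2e^{-xt}$ for $x>0$. Splitting this test function by a cutoff supported in $[0,t_0)$ and equal to 1 near 0, we obtain
\[
2\sum_j(x-z_j)^{-3}=O(x^{-4})\qquad\text{as }x\to+\infty .
\]

The left side is the second derivative of
\[
\Psi(x):=\sum_j\Bigl(\frac1{x-z_j}+\frac1{z_j}\Bigr).
\]
Since $|x-z_j|\ge\max(x,|z_j|)$, dominated convergence shows that $\Psi'(x)\to0$. Thus $\Psi(x)=\Psi_\infty+O(x^{-2})$ for some constant $\Psi_\infty$. On the other hand, the hypothesis $N_P(r)=o(r)$ gives
\[
\Bigl|\Psi(x)-\sum_{|z_j|\le x}\frac1{z_j}\Bigr|\le\frac{\#\{j:|z_j|\le x\}}x+x\sum_{|z_j|>x}|z_j|^{-2}=o(1).
\]
The series $\sum\re(1/z_j)$, whose terms are negative, therefore converges to $\re\Psi_\infty$. It follows that
\[
\sum_j\re\frac1{x-z_j}=O(x^{-2}).
\]
Each term here is positive and asymptotic to $1/x$, so the sum must be empty.
\end{proof}

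\begin{proof}[Proof of Theorem~\ref{main.thm}(ii)]
By Proposition~\ref{dichotomy.prop}, it suffices to derive a contradiction from the assumption that $P$ is nontrivial and $\calR_P=\emptyset$.

Under this assumption, $\nu_0=0$ and $T(\nu)$ is entire. By Theorem~\ref{concave.thm} and continuity, $F$ is strictly concave in $\nu^2$ on $[0,\infty)$. By Proposition~\ref{B.prop}(a), we have $\tau=e^q$ with $\deg q\le n+1$. Since $\tau(0)=1$, we can take $q(0)=0$. Then $q$ is real, because $\tau$ is real on $\bbR$, and $q$ is odd, because $\tau(\nu)\tau(-\nu)=1$.

By \eqref{sum.rule}, $q$ vanishes at the zeros of the odd polynomial $c$. These are simple, and $\deg c=n-1$. Hence
\[
q(\nu)=c(\nu)(q_0+q_1\nu^2)
\]
for some $q_0,q_1\in\bbR$. The second identity of \eqref{sum.rule} now gives
\begin{equation}\label{collinear}
F(k)=q_0+q_1k^2,\qquad k=0,1,\dots,\nh-1 .
\end{equation}
For $n\ge6$ this puts three points of the graph of $F$, as a function of $\nu^2$, on a line. That contradicts strict concavity.

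Suppose that $n=4$ and $V=0$. At $\nu=2$ we have $e^-_\omega\equiv1$, and constants are harmonic on $X$. Thus $u^-_\omega\equiv1$ and $T(2)=0$, so that $F(2)=0$ and $q(2)=0$. Since $c(2)\ne0$, the identity \eqref{collinear} holds for $k=2$ as well, and we reach the same contradiction.

Suppose that $n=4$ and $X=\bbH^5$. Then $q_1=0$ by Proposition~\ref{B.prop}(c), and so $F(0)=F(1)$. This is impossible, because $F$ is nondecreasing and strictly concave by Theorem~\ref{concave.thm}.

Finally, let $n=2$. Since $\Theta$ vanishes for $t>0$, \eqref{theta.small} gives $I_2=0$. Let $\mathrm{Scal}$ denote the scalar curvature and $\mathrm{Ric}_0$ the trace-free Ricci tensor. In dimension three, $|\mathrm{Rm}|^2-|\mathrm{Ric}|^2=3|\mathrm{Ric}_0|^2$. The standard formula for the second heat invariant \cite[\S4.1]{Gil} thus shows that $I_2$ is a nonzero multiple of
\[
\int_X\Bigl[30\bigl(1-V+\tfrac16\mathrm{Scal}\bigr)^2+|\mathrm{Ric}_0|^2\Bigr]dg .
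\]
Hence $g$ is Einstein, and so has constant curvature $-1$, and then $V=0$. In the universal cover $\bbH^3$, each component of the preimage of the simply connected set $X\setminus K$ is the complement of a ball. Any two such sets intersect, so the covering has only one sheet. Thus $P$ is trivial, which is the desired contradiction.
\end{proof}

\end{document}
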